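\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ent}{\mathfrak{e}}
\newcommand{\Om}{\Omega}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Generic analytic obstacles always scatter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider acoustic scattering by a bounded penetrable obstacle in $\bbR^d$, $d\ge2$, with connected real analytic boundary. We prove that a generic obstacle of this kind scatters every nonzero entire incident wave, at every wave number, and for every constant or polynomial refractive index other than $1$. Genericity holds both in the sense of Baire and almost surely, for any prescribed radius of analyticity. The same conclusion holds for sound-soft obstacles. The proof has two parts. First, a Hadamard-type estimate shows that a non-scattering obstacle is locally determined, in a H\"older continuous way, by the incident wave and finitely many numbers. The wave is allowed to vanish on the boundary. Second, we deduce that the non-scattering shapes form countably many sets whose metric entropy is smaller than that of any ball of analytic functions.
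\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that analyticity of the boundary, which is essentially necessary for a penetrable obstacle to be invisible to some incident wave, is almost never sufficient.

A number $k>0$ is a non-scattering wave number of an obstacle if some nonzero incident wave with this wave number produces no scattered field outside the obstacle. For Herglotz waves this means that the far field operator has a kernel. Balls have infinitely many non-scattering wave numbers \cite{CM}. Every such number is an interior transmission eigenvalue, and every homogeneous obstacle has infinitely many real transmission eigenvalues \cite{CGH}. However, a transmission eigenfunction is defined only inside the obstacle, and one must decide whether it extends to an incident wave. We refer to \cite{CCH,CK} for the background.

Obstructions to such an extension have mostly come from singularities of the boundary. Bl{\aa}sten, P\"aiv\"arinta and Sylvester \cite{BPS} proved that corners always scatter; see also \cite{EH,PSV}. Cakoni and Vogelius \cite{CV}, and Salo and Shahgholian \cite{SS}, related the problem to free boundaries. For an analytic refractive index, the boundary of a non-scattering Lipschitz obstacle is analytic near each point where the contrast and the incident wave do not vanish. These results leave the analytic obstacles undecided, and among them both behaviors must be expected. Non-scattering examples arise from quadrature domains \cite{KLSS,SS}. In the other direction, Vogelius and Xiao \cite{VX} proved finiteness of the set of non-scattering wave numbers for certain planar obstacles and classes of waves, and Hovsepyan and Vogelius \cite{HV} gave criteria for a planar analytic obstacle to scatter a given wave. For sound-soft planar obstacles, eigenfunctions that do not extend were discussed by Eckmann and Pillet \cite{EP}. To our knowledge, it has remained open whether a typical analytic penetrable obstacle has any non-scattering wave numbers.

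We prove that it has none, in every dimension. The exceptional set of shapes is chosen once for all wave numbers, all constant or polynomial indices, and all entire incident waves. No growth condition and no nonvanishing condition is imposed on the waves. We do not characterize the exceptional set, and the result does not decide the question for any individual shape.

The main new ingredient is a stability estimate, which replaces the search for a singularity by a counting argument. By a Hadamard-type variation formula, cf.\ \cite{He}, a displacement $V$ of the boundary produces a surface source proportional to $Vv$, where $v$ is the incident wave. If neither the original nor the displaced obstacle scatters, this source must be balanced by a change of $v$. Thus the wave controls the shape. This is related to the stability of the free boundary in the obstacle problem \cite{Sch}, but here the solution has no sign and the right-hand side may vanish. Next, solutions of the Helmholtz equation in a large ball have smaller metric entropy than analytic functions on the boundary. There are therefore too few incident waves to account for all analytic shapes. Comparisons of entropies go back to Kolmogorov and Vitushkin, see \cite{KT}. In inverse problems they were used by Mandache \cite{Ma} to prove instability; see also \cite{KRS}.

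Section \ref{sec2} contains the hypotheses and the statements. In Section \ref{sec3} we estimate the entropy of incident waves and collect some facts on analytic functions. The stability estimate and the main results are proved in Section \ref{sec4}.

{\bf Notations.} We write $B_R$ for the open ball of radius $R$ centered at $0\in\bbR^d$, and $\|\cdot\|_\infty$ for the supremum norm. On a hypersurface $\Sigma$ we denote by $dS$ the surface measure and by $D(y,t)$ the geodesic ball with center $y$ and radius $t$. For a subset $E$ of a normed space, $N(E,\varepsilon)$ is the least number of sets of diameter at most $\varepsilon$ that cover $E$. We put
\begin{equation}\label{ent}
\ent(E)=\limsup_{\varepsilon\to0}\frac{\log N(E,\varepsilon)}{(\log(1/\varepsilon))^d}.
\end{equation}
For sets of functions this is always computed in the supremum norm. The value of $\ent(E)$ does not change if $E$ is replaced by its closure, or $N(E,\varepsilon)$ by $N(E,C\varepsilon)$. Throughout, $\kappa=e(d+1)\sqrt d$.

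\section{Assumptions and main results}\label{sec2}

We describe the obstacles as normal graphs over a reference hypersurface.

\begin{hypothesis}\label{hyp}
We assume the following.
\begin{itemize}
\item[(i)] $\Om\subset\bbR^d$, $d\ge2$, is a bounded domain whose boundary $\Sigma$ is a connected real analytic hypersurface with outer unit normal $\nu$.
\item[(ii)] The number $\tau>0$ is so small that $(y,s)\mapsto y+s\nu(y)$ is a diffeomorphism of $\Sigma\times[-2\tau,2\tau]$ onto its image.
\item[(iii)] The ball $B_r$ contains this image and $\Om$.\hfill$\Diamond$
\end{itemize}
\end{hypothesis}

Let $\cA$ be the set of real analytic functions $h\colon\Sigma\to\bbR$ with $\|h\|_\infty<\tau$. For $h\in\cA$ let $\Om_h$ be the bounded domain with boundary
\[
\Sigma_h=\{y+h(y)\nu(y):y\in\Sigma\},
\]
and let $\chi_h$ be its characteristic function.

Let $R>r$ and $k>0$. An {\em incident wave} in $B_R$ is a nonzero complex valued solution $v$ of $\Delta v+k^2v=0$ in a ball containing $\overline{B_R}$. Examples are the fields of point sources outside $\overline{B_R}$, and all nonzero entire solutions. Among the latter are the plane waves and the Herglotz waves
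\begin{equation}\label{herg}
v(x)=\int_{S^{d-1}}e^{ikx\cdot\omega}\psi(\omega)\,d\omega,\qquad 0\ne\psi\in L^2(S^{d-1}).
\end{equation}
The refractive index $n$ is a real polynomial on $\bbR^d$ with $n\not\equiv1$; constants give homogeneous obstacles. The scattered field $w\in H^2_{\rm loc}(\bbR^d)$ is the outgoing solution of
\[
\Delta w+k^2\big(1+(n-1)\chi_h\big)w=k^2(1-n)\chi_hv.
\]
We say that $(\Om_h,n)$ {\em does not scatter} $v$ if the far field pattern of $w$ is zero. Since the exterior of $\Om_h$ is connected, Rellich's lemma and unique continuation \cite{CK} show that this is equivalent to $w=0$ outside $\Om_h$. In that case
\begin{equation}\label{over}
w\in H^2(\bbR^d),\qquad w=0\ \text{ a.e. outside }\Om_h,\qquad \Delta w+bw=\chi_hf,
\end{equation}
where $b=k^2n$ and $f=k^2(1-n)v$. Similarly, the sound-soft obstacle $\Om_h$ does not scatter $v$ if and only if $v=0$ on $\Sigma_h$.

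\begin{definition}\label{exc}
The {\em exceptional set} $\cE_R$ consists of all $h\in\cA$ for which there exist $k>0$ and an incident wave $v$ in $B_R$ such that either $v=0$ on $\Sigma_h$, or $(\Om_h,n)$ does not scatter $v$ for some real polynomial $n\not\equiv1$. The set $\cE_H$ is defined in the same way using only Herglotz waves.
\end{definition}

Thus, if $h\in\cA\setminus\cE_R$ for some $R$, then $\Om_h$ scatters every nonzero entire wave, at every wave number and for every index.

Next, we introduce the spaces in which genericity is measured. Let $\{\varphi_j\}_{j\ge1}$ be a real orthonormal basis of $L^2(\Sigma)$ with $-\Delta_\Sigma\varphi_j=\mu_j^2\varphi_j$ and $0=\mu_1\le\mu_2\le\cdots$. By Weyl's law we can fix $A>0$ such that
\begin{equation}\label{weyl}
\mu_j\le Aj^{1/(d-1)},\qquad j\ge1.
\end{equation}
For $\rho>0$ let $X_\rho$ be the real Hilbert space of functions $h=\sum_jh_j\varphi_j$ with
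\[
\|h\|_\rho^2=\sum_je^{2\rho\mu_j}h_j^2<\infty.
\]
It embeds continuously in $C(\Sigma)$. A real function on $\Sigma$ is analytic if and only if it belongs to some $X_\rho$, see \cite{Se}. We also use the Fr\'echet space $X_\infty=\bigcap_\rho X_\rho$. Given $h_0\in X_\rho$ and $a>0$, we define a random element of $X_\rho$ by
\begin{equation}\label{rand}
h=h_0+a\sum_{j\ge1}e^{-2\rho\mu_j}\xi_j\varphi_j,
\end{equation}
where the $\xi_j$ are independent and uniformly distributed on $[-1,1]$. If $h_0\in\cA$ and $a$ is small, then $h\in\cA$ for all values of the $\xi_j$.

\begin{theorem}[Generic analytic obstacles always scatter]\label{main}
Assume Hypothesis \ref{hyp}. Let $\rho>0$ and $R\ge\kappa^2r\,e^{324A\rho}$. Then:
\begin{itemize}
\item[(i)] The set $\cE_R\cap X_\rho$ is meager in $X_\rho$.
\item[(ii)] For every $h_0\in X_\rho$ and $a>0$, the function \eqref{rand} almost surely does not belong to $\cE_R$.
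\item[(iii)] Let $\Gamma\subset C(\Sigma)$ be a countable union of Lipschitz images of finite dimensional cubes. Then {\rm(i)} and {\rm(ii)} remain true with $\cE_R$ replaced by $\{h:(h+\Gamma)\cap\cE_R\ne\emptyset\}$.
\item[(iv)] The set $\cE_H\cap X_\infty$ is meager in $X_\infty$.
\end{itemize}
\end{theorem}

In (iii) one may take for $\Gamma$ the linear span of all the $\varphi_j$. Hence a generic obstacle cannot be made non-scattering by adjusting finitely many of its coefficients, together with $k$, $n$ and $v$. Theorem \ref{main} follows from a quantitative statement that does not involve $\rho$.

\begin{theorem}[Entropy of the non-scattering shapes]\label{entropy}
Assume Hypothesis \ref{hyp}, and let $R\ge\kappa^2r$. Then $\cE_R$ is contained in a countable union of sets $E\subset C(\Sigma)$, each of which satisfies
\begin{equation}\label{entbound}
\ent(E)\le3^{d+1}\big(\log(R/r)\big)^{1-d}.
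\end{equation}
The set $\cE_H$ is contained in a countable union of sets $E$ with $\ent(E)=0$.
\end{theorem}

\begin{corollary}\label{cor}
Assume Hypothesis \ref{hyp}, and let $0<\rho\le\infty$. For all $h$ in a dense $G_\delta$ subset of $\cA\cap X_\rho$, the far field operator of $(\Om_h,n)$ is injective for every $k>0$ and every real polynomial $n\not\equiv1$. In particular, there are strictly convex analytic obstacles with this property arbitrarily close to a ball.
\end{corollary}

\begin{remark}
It is essential that the incident waves are defined on a fixed larger set. Let $h\in\cA$ and let $n\ne1$ be a positive constant. By \cite{CGH} there are $k>0$ and $0\ne w\in H^2_0(\Om_h)$ with $(\Delta+k^2)(\Delta+k^2n)w=0$. By \cite{MN}, $w$ extends analytically across $\Sigma_h$. Hence $(\Delta+k^2n)w$ extends to a wave in some neighborhood of $\overline{\Om_h}$, and this wave is not scattered; cf.\ \cite{CV,SS}.\hfill$\Diamond$
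\end{remark}

\section{Preliminaries: metric entropy and analytic functions}\label{sec3}

\subsection{The entropy of incident waves}
We recall that a ball of radius $M$ in a real normed space of dimension $D$ can be covered by $(1+2M/\varepsilon)^D$ balls of radius $\varepsilon$. In particular, finitely many bounded parameters do not contribute to \eqref{ent}.

\begin{lemma}\label{transfer}
Let $Z$ be a set, and let $H,W,z$ be maps from $Z$ to normed spaces. Assume that $z(Z)$ is a bounded subset of a finite dimensional space, and that
\[
\|H(\sigma)-H(\sigma')\|\le C\big(\|W(\sigma)-W(\sigma')\|+\|z(\sigma)-z(\sigma')\|\big)^{4/5},\qquad\sigma,\sigma'\in Z.
\]
Then $\ent(H(Z))\le(5/4)^d\,\ent(W(Z))$.
\end{lemma}

\begin{proof}
Cover $W(Z)$ and $z(Z)$ by sets of diameter at most $\varepsilon^{5/4}$, and intersect their preimages. This gives
\[
N(H(Z),2C\varepsilon)\le N(W(Z),\varepsilon^{5/4})\,N(z(Z),\varepsilon^{5/4}).
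\]
The logarithm of the last factor is $O(\log(1/\varepsilon))$, and $d\ge2$.
\end{proof}

For an integer $m\ge1$ let $\cV_{R,m}$ be the set of solutions of $\Delta v+k^2v=0$ in $B_R$ such that $1/m\le k\le m$ and $|v|\le m$ in $B_R$. We regard it as a subset of $C(\overline{B_r})$. By interior estimates it is bounded in $C^2(\overline{B_r})$. The point of the next lemma is that the bound does not depend on $m$.

\begin{lemma}\label{waves}
If $R\ge\kappa^2r$, then $\ent(\cV_{R,m})\le2^{d+1}(\log(R/r))^{1-d}$.
\end{lemma}

\begin{proof}
Let $v\in\cV_{R,m}$ have wave number $k$. The function $e^{kt}v(x)$ is harmonic in the ball of radius $R$ in $\bbR^{d+1}$, and is bounded there by $M=me^{mR}$. The derivative estimates for harmonic functions \cite[Theorem 2.10]{GT} give, for $|\alpha|=j$,
\[
|\partial^\alpha v(0)|\le M\big((d+1)j/R\big)^j\le M\,j!\,\big(e(d+1)/R\big)^j.
\]
By the multinomial formula, $\sum_{|\alpha|=j}j!\,|x^\alpha|/\alpha!\le(\sqrt d\,|x|)^j$. Therefore the homogeneous part of degree $j$ of the Taylor series of $v$ is bounded on $\overline{B_r}$ by $Mq^j$, where
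\[
q=\kappa r/R\le(r/R)^{1/2}<1/2.
\]
Since $v$ is analytic, the series converges to $v$ on $\overline{B_r}$. Let $0<\varepsilon<1$ and
\[
L=\Big\lceil\frac{2\log(1/\varepsilon)}{\log(R/r)}\Big\rceil.
\]
Then the Taylor polynomial $T_Lv$ of degree $L$ satisfies $\|T_Lv\|_\infty\le2M$ and $\|v-T_Lv\|_\infty\le M\varepsilon$ on $\overline{B_r}$.

Choose $k'\in\{1/m+i\varepsilon:i=0,1,\dots\}$ with $k-\varepsilon<k'\le k$. There are at most $1+m/\varepsilon$ possible values of $k'$. The function $\tilde v(x)=v(k'x/k)$ belongs to $\cV_{R,m}$, has wave number $k'$, and satisfies $\|v-\tilde v\|_\infty\le C\varepsilon$ on $\overline{B_r}$.

For fixed $k'$, the equation $\partial_d^2\tilde v=-(k')^2\tilde v-\sum_{i<d}\partial_i^2\tilde v$ expresses $T_L\tilde v$ linearly through the numbers $\partial^\alpha\tilde v(0)$ with $|\alpha|\le L$ and $\alpha_d\le1$. So the polynomials $T_L\tilde v$ lie in a space of real dimension at most $4(L+1)^{d-1}$. Consequently,
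\[
\log N(\cV_{R,m},C\varepsilon)\le\log(1+m/\varepsilon)+4(L+1)^{d-1}\log(1+4M/\varepsilon).
\]
It remains to divide by $(\log(1/\varepsilon))^d$ and let $\varepsilon\to0$.
\end{proof}

\subsection{Sets of small entropy are negligible}

\begin{lemma}\label{null}
Let $E\subset C(\Sigma)$ be closed, and assume that $\ent(E)<\frac13(4A\rho)^{1-d}$. Then the function \eqref{rand} almost surely does not belong to $E$, and $E$ contains no ball of $X_\rho$.
\end{lemma}

\begin{proof}
Let $S\subset C(\Sigma)$ be a closed set of diameter at most $\varepsilon$. On $S$ the coefficient $\int_\Sigma h\varphi_j\,dS$ ranges over an interval of length at most $|\Sigma|^{1/2}\varepsilon$. Hence the event $h\in S$ confines $\xi_j$ to an interval of length at most $a^{-1}|\Sigma|^{1/2}\varepsilon e^{2\rho\mu_j}$. Put
\[
J_\varepsilon=\Big\lfloor\Big(\frac{\log(1/\varepsilon)}{4A\rho}\Big)^{d-1}\Big\rfloor.
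\]
By \eqref{weyl}, $e^{2\rho\mu_j}\le\varepsilon^{-1/2}$ for $j\le J_\varepsilon$. For small $\varepsilon$, each of the first $J_\varepsilon$ intervals thus has probability at most $\varepsilon^{1/3}$. By independence,
\[
\mathbb{P}(h\in E)\le N(E,\varepsilon)\exp\big(-\tfrac13J_\varepsilon\log(1/\varepsilon)\big).
\]
The right-hand side tends to zero by the assumption on $\ent(E)$.

Finally, $\|h-h_0\|_\rho\le a\big(\sum_je^{-2\rho\mu_j}\big)^{1/2}$ for all values of the $\xi_j$. If $E$ contained a ball of $X_\rho$ with center $h_0$, then for small $a$ the probability above would be one.
\end{proof}

\subsection{Functions of finite vanishing order}
Let $p\ge1$ be an integer and let $M\ge1$. We call $F\in C(\Sigma)$ {\em $(p,M)$-nondegenerate} if
\begin{equation}\label{nondeg}
\int_{D(y,t)}|F|^2\,dS\ge M^{-1}t^p\qquad\text{for all }y\in\Sigma,\ 0<t\le1.
\end{equation}

\begin{lemma}\label{order}
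Every complex valued real analytic function $F\not\equiv0$ on $\Sigma$ is $(p,M)$-nondegenerate for some $p$ and $M$.
\end{lemma}

\begin{proof}
Since $\Sigma$ is connected, $F$ vanishes to finite order at each point. The order is upper semicontinuous, so it is bounded on $\Sigma$ by some $l$. By compactness, the Taylor polynomial of degree $l$ of $F$, in normal coordinates at $y$, has a coefficient of modulus at least $c>0$, uniformly in $y$. By scaling and equivalence of norms on polynomials of degree $l$, its norm in $L^2(D(y,t))$ is at least $c\,t^{l+(d-1)/2}$ for small $t$. The norm of the Taylor remainder is at most $Ct^{l+1+(d-1)/2}$. This proves \eqref{nondeg} with $p=2l+d-1$ for small $t$, and increasing $M$ covers all $t\le1$.
\end{proof}

\begin{lemma}\label{interp}
Let $F$ be $(p,M)$-nondegenerate, and put $\ell=4(p+1)$. Assume that $\|V\|_{C^\ell(\Sigma)}\le2M$ and $\delta:=\|V\|_\infty\le1$. Then
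\begin{equation}\label{interp1}
\|V\|_{C^1(\Sigma)}\le C\delta^{1-1/\ell},\qquad\int_\Sigma|V|^2|F|^2\,dS\ge c\,\delta^{2+p/\ell},
\end{equation}
where $C,c>0$ depend only on $\Sigma$, $p$ and $M$.
\end{lemma}

\begin{proof}
The first estimate is the interpolation inequality between $C(\Sigma)$ and $C^\ell(\Sigma)$. It implies that $|V|\ge\delta/2$ on $D(y_0,c\,\delta^{1/\ell})$, where $y_0$ is a maximum point of $|V|$. The second estimate now follows from \eqref{nondeg}.
\end{proof}

\section{The proofs of the main results}\label{sec4}

\subsection{Stability of non-scattering shapes}
In this subsection constants may depend on $\Sigma,\tau,r$ and on the parameters $p,M$. We put $\ell=4(p+1)$. Norms of $b$, $f$ and $g$ are taken over $\overline{B_r}$.

Divide $[-r,r]^d$ into finitely many equal cubes of side at most $\pi/\sqrt{2M}$. Let $P$ be the orthogonal projection in $L^2(\bbR^d)$ onto the span of their characteristic functions. It has finite rank. The Poincar\'e inequality on each cube gives
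\begin{equation}\label{poin}
\|u\|_{L^2}^2\le\|Pu\|_{L^2}^2+\frac1{2M}\|\nabla u\|_{L^2}^2
\end{equation}
for all $u\in H^1(\bbR^d)$ supported in $B_r$.

Consider two solutions $(h_i,b_i,f_i,w_i)$, $i=1,2$, of \eqref{over}, with $h_i\in\cA$, real $b_i$, and
\begin{equation}\label{apriori}
\|h_i\|_{C^\ell(\Sigma)}\le M,\qquad\|b_i\|_\infty\le M,\qquad\|f_i\|_{C^1}\le M,\qquad\|w_i\|_{L^2}\le M.
\end{equation}
We denote
\begin{equation}\label{diffs}
\begin{gathered}
V=h_1-h_2,\qquad\delta=\|V\|_\infty,\qquad F(y)=f_1\big(y+h_1(y)\nu(y)\big),\\
\eta=\|b_1-b_2\|_\infty+\|f_1-f_2\|_\infty+\|P(w_1-w_2)\|_{L^2}.
\end{gathered}
\end{equation}

\begin{lemma}[Hadamard-type estimate]\label{had}
Under the assumptions \eqref{over} and \eqref{apriori},
\begin{equation}\label{had1}
\int_\Sigma V^2|F|^2\,dS\le C\big(\delta^{3/2}+\eta\big)\|V\|_{C^1(\Sigma)}.
\end{equation}
\end{lemma}

We postpone the proof to Subsection \ref{sub43}. No invertibility of $\Delta+b_i$ and no simplicity of eigenvalues is assumed. The finite rank term in $\eta$ takes their place.

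\begin{lemma}\label{stab1}
Assume in addition that $F$ is $(p,M)$-nondegenerate. Then there are $\delta_0,C>0$ such that $\delta\le\delta_0$ implies $\delta\le C\eta^{4/5}$.
\end{lemma}

\begin{proof}
We may assume that $0<\delta\le1$. By \eqref{had1} and \eqref{interp1},
\[
c\,\delta^{2+p/\ell}\le C\big(\delta^{3/2}+\eta\big)\delta^{1-1/\ell}.
\]
Since $(p+1)/\ell=1/4$, this says that $\delta^{5/4}\le C(\delta^{3/2}+\eta)$. For small $\delta$ the first term on the right can be absorbed.
\end{proof}

The lemma gives no information when $f$ vanishes on the whole boundary. In that case the boundary is a level set, and we use the following estimate instead.

\begin{lemma}\label{stab2}
For $i=1,2$ let $h_i\in\cA$ and $g_i\in C^2(\overline{B_r})$ satisfy $\|h_i\|_{C^\ell(\Sigma)}\le M$, $\|g_i\|_{C^2}\le M$, and $g_i=0$ on $\Sigma_{h_i}$. Assume that
\begin{equation}\label{defG}
G(y)=\nu(y)\cdot\nabla g_1\big(y+h_1(y)\nu(y)\big)
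\end{equation}
is $(p,M)$-nondegenerate. Then there are $\delta_0,C>0$ such that $\delta=\|h_1-h_2\|_\infty\le\delta_0$ implies $\delta\le C\|g_1-g_2\|_\infty^{4/5}$.
\end{lemma}

\begin{proof}
Let $V=h_1-h_2$. By Taylor's formula along the normal line,
\[
(g_1-g_2)\big(y+h_2(y)\nu(y)\big)=g_1\big(y+h_2(y)\nu(y)\big)=-G(y)V(y)+O(\delta^2).
\]
Take the norm in $L^2(\Sigma)$ and apply \eqref{interp1}. For $\delta\le1$ we obtain
\[
\delta^{5/4}\le\delta^{1+p/(2\ell)}\le C\big(\|g_1-g_2\|_\infty+\delta^2\big),
\]
and the last term can be absorbed for small $\delta$.
\end{proof}

\subsection{The size of the exceptional set}

\begin{proof}[Proof of Theorem \ref{entropy}]
{\em Step 1: three families of configurations.} For integers $p,m\ge1$ let $\mathcal{P}_m$ be the set of real polynomials of degree at most $m$ whose coefficients are bounded by $m$. In each of the following sets we require that $h\in\cA$ and $\|h\|_{C^{4(p+1)}(\Sigma)}\le m$.
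\begin{itemize}
\item $Z^1_{p,m}$ consists of the tuples $(h,k,n,v,w)$ with the following properties: $v\in\cV_{R,m}$ has wave number $k\in[1/m,m]$; $n\in\mathcal{P}_m$; $\|w\|_{L^2}\le m$; the relations \eqref{over} hold with $b=k^2n$ and $f=k^2(1-n)v$; and $y\mapsto f(y+h(y)\nu(y))$ is $(p,m)$-nondegenerate.
\item $Z^2_{p,m}$ consists of the pairs $(h,g)$ such that $g\in\cV_{R,m}$, $g=0$ on $\Sigma_h$, and the function $G$ formed from $(h,g)$ as in \eqref{defG} is $(p,m)$-nondegenerate.
\item $Z^3_{p,m}$ is defined as $Z^2_{p,m}$, but with $g\in\mathcal{P}_m$.
\end{itemize}

We claim that every $h\in\cE_R$ is the first component of an element of one of these sets. Note first that $\nu(y)$ is transversal to $\Sigma_h$ at $y+h(y)\nu(y)$. Thus, if $g=0$ on $\Sigma_h$ and $G\equiv0$, then $\nabla g=0$ on $\Sigma_h$.

Suppose that an incident wave $v$ vanishes on $\Sigma_h$, and take $g=v$. If $G\equiv0$, then $v$ has zero Cauchy data on $\Sigma_h$. This forces $v\equiv0$ by Holmgren's theorem, a contradiction. So $G\not\equiv0$, and by Lemma \ref{order} we have $(h,v)\in Z^2_{p,m}$ for some $p$ and all large $m$.

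Suppose next that a nonzero real polynomial vanishes on $\Sigma_h$, and let $g$ be one of least degree. It is not constant. If $G\equiv0$, then a nonzero partial derivative of $g$ vanishes on $\Sigma_h$, contrary to minimality. Hence $(h,g)\in Z^3_{p,m}$ for some $p,m$.

In the remaining case $(\Om_h,n)$ does not scatter some wave $v$, and neither $v$ nor $1-n$ vanishes identically on $\Sigma_h$. Since $\Sigma_h$ is connected and analytic, their product does not vanish identically there. By Lemma \ref{order}, $(h,k,n,v,w)\in Z^1_{p,m}$ for some $p,m$. This proves the claim.

{\em Step 2: the entropy of each family.} Fix $p$ and $m$. All elements of the three sets satisfy the bounds in Lemma \ref{stab1} or Lemma \ref{stab2} with a common $M\ge m$. Let $\delta_0$ be the smaller of the two thresholds in these lemmas. By the Arzel\`a--Ascoli theorem, each $Z^i_{p,m}$ splits into finitely many parts $Z$ such that the set $E$ of first components of $Z$ has diameter at most $\delta_0$ in $C(\Sigma)$.

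Let $i=1$. The parameter $z=(k,n,Pw)$ ranges over a bounded subset of a finite dimensional space. For two elements of $Z$, the quantity $\eta$ in \eqref{diffs} satisfies
\[
\eta\le C\big(\|v_1-v_2\|_\infty+\|z_1-z_2\|\big).
\]
By Lemma \ref{stab1}, Lemma \ref{transfer} applies with $H=h$ and $W=v$. Together with Lemma \ref{waves}, it gives
\begin{equation}\label{final}
\ent(E)\le(5/4)^d\,\ent(\cV_{R,m})\le3^{d+1}\big(\log(R/r)\big)^{1-d}.
\end{equation}
For $i=2$ the same bound follows from Lemma \ref{stab2}, with $W=g$ and $z=0$. For $i=3$ we take $W=0$ and $z=g$, and obtain $\ent(E)=0$. There are countably many sets $E$, and by Step 1 they cover $\cE_R$. This proves \eqref{entbound}.

{\em Step 3: Herglotz waves.} Let $\cV^H_m$ be the set of waves \eqref{herg} with $1/m\le k\le m$ and $\|\psi\|_{L^1}\le m$. Every Herglotz wave belongs to $\cV^H_m$ for all large $m$. Since $\cV^H_m\subset\cV_{R,m}$ for every $R$, Lemma \ref{waves} gives $\ent(\cV^H_m)=0$. Repeat Steps 1 and 2 with $\cV^H_m$ in place of $\cV_{R,m}$. The first inequality in \eqref{final} then gives $\ent(E)=0$.
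\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The assumption on $R$ gives $R\ge\kappa^2r$ and $\log(R/r)>81\cdot4A\rho$. Since $81^{d-1}\ge3^{d+2}$ for $d\ge2$, each set $E$ in \eqref{entbound} satisfies
\[
\ent(E)<\tfrac13(4A\rho)^{1-d}.
\]
The same holds for its closure $\overline E$ in $C(\Sigma)$. The set $\overline E\cap X_\rho$ is closed in $X_\rho$. By Lemma \ref{null} it has empty interior, and it has probability zero for \eqref{rand}. Taking the countable union proves (i) and (ii).

Let $\Gamma_0$ be a Lipschitz image of a finite dimensional cube. Then $\log N(\Gamma_0,\varepsilon)=O(\log(1/\varepsilon))$, and the set of differences $E-\Gamma_0$ satisfies
\[
N(E-\Gamma_0,2\varepsilon)\le N(E,\varepsilon)\,N(\Gamma_0,\varepsilon).
\]
Hence $\ent(E-\Gamma_0)\le\ent(E)$. The set in (iii) is covered by countably many sets $E-\Gamma_0$, and the previous argument applies to it.

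To prove (iv), let $\ent(E)=0$, and suppose that $\overline E\cap X_\infty$ has an interior point $h_0$ in $X_\infty$. Then $\overline E$ contains $\{h\in X_\infty:\|h-h_0\|_{\rho'}<a\}$ for some $\rho',a>0$. As $X_\infty$ is dense in $X_{\rho'}$, the set $\overline E$ contains a ball of $X_{\rho'}$. This contradicts Lemma \ref{null}. Thus $\overline E\cap X_\infty$ is nowhere dense, and (iv) follows from the last assertion of Theorem \ref{entropy}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The far field operator maps $\psi\in L^2(S^{d-1})$ to the far field pattern produced by the incident wave \eqref{herg}. If it has a kernel for some $k$ and $n$, then $h\in\cE_H$. We have $\cE_H\subset\cE_R$ for all $R$, and $\cA\cap X_\rho$ is open in $X_\rho$. The first assertion therefore follows from Theorem \ref{main} (i), (iv) and Baire's theorem. For the second, let $\Om$ be a ball, and note that $X_\rho$ embeds continuously in $C^2(\Sigma)$.
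\end{proof}

\subsection{The proof of Lemma \ref{had}}\label{sub43}
We use the coordinates $x=y+s\nu(y)$, $|s|\le2\tau$. In them $dx=J(y,s)\,ds\,dS(y)$, where $J$ is smooth and bounded above and below by positive constants.

{\em Step 1: the equation for the difference.} Put $u=w_1-w_2$. Subtracting the two equations \eqref{over}, we obtain
\begin{equation}\label{equ}
\Delta u+b_1u=(\chi_{h_1}-\chi_{h_2})f_1+\theta,\qquad\theta=\chi_{h_2}(f_1-f_2)-(b_1-b_2)w_2.
\end{equation}
By \eqref{apriori}, $\|\theta\|_{L^2}\le C\eta$. The first term on the right of \eqref{equ} is supported in the layer
\[
\Lambda=\{y+s\nu(y):\ \min(h_1(y),h_2(y))\le s\le\max(h_1(y),h_2(y))\},
\]
whose volume is at most $C\delta$.

{\em Step 2: the energy estimate.} We claim that
\begin{equation}\label{energy}
\|u\|_{H^1}\le C\big(\delta^{3/2}+\eta\big).
\end{equation}
Since $w_i$ vanishes outside $\Om_{h_i}$, we have $u(y+s\nu(y))=0$ for $\max(h_1(y),h_2(y))<s<2\tau$. Each normal line meets $\Lambda$ in a segment of length at most $\delta$. On almost every such segment $u$ is absolutely continuous and vanishes at the outer endpoint. The one-dimensional Poincar\'e inequality therefore gives
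\[
\|u\|_{L^2(\Lambda)}\le C\delta\|\nabla u\|_{L^2},\qquad\text{and hence}\qquad\int_\Lambda|f_1u|\,dx\le C\delta^{3/2}\|\nabla u\|_{L^2}.
\]
Multiply \eqref{equ} by $\overline u$ and integrate by parts over $\bbR^d$. This yields
\[
\|\nabla u\|_{L^2}^2\le M\|u\|_{L^2}^2+C\delta^{3/2}\|\nabla u\|_{L^2}+C\eta\|u\|_{L^2}.
\]
By \eqref{poin} and the definition of $\eta$,
\[
M\|u\|_{L^2}^2\le M\eta^2+\tfrac12\|\nabla u\|_{L^2}^2.
\]
It follows that $\|\nabla u\|_{L^2}^2\le C\eta^2+C(\delta^{3/2}+\eta)\|\nabla u\|_{L^2}$. Together with \eqref{poin}, this proves \eqref{energy}.

{\em Step 3: the boundary variation.} Fix $\zeta\in C_c^\infty(-2\tau,2\tau)$ with $\zeta=1$ on $[-\tau,\tau]$. Define
\[
\phi\big(y+s\nu(y)\big)=\zeta(s)V(y)\overline{F(y)},
\]
and extend $\phi$ by zero to $\bbR^d$. By \eqref{apriori}, $\|F\|_{C^1(\Sigma)}\le C$, so that $\|\phi\|_{H^1}\le C\|V\|_{C^1(\Sigma)}$. On $\Lambda$ we have
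\[
f_1\big(y+s\nu(y)\big)J(y,s)=F(y)J(y,h_1(y))+O(\delta).
\]
Consequently,
\begin{equation}\label{variation}
\begin{split}
\int_{\bbR^d}(\chi_{h_1}-\chi_{h_2})f_1\phi\,dx
&=\int_\Sigma V(y)\overline{F(y)}\int_{h_2(y)}^{h_1(y)}f_1\big(y+s\nu(y)\big)J(y,s)\,ds\,dS(y)\\
&=\int_\Sigma V(y)^2|F(y)|^2J(y,h_1(y))\,dS(y)+O(\delta^3).
\end{split}
\end{equation}
On the other hand, by \eqref{equ} the left-hand side of \eqref{variation} equals
\[
\int_{B_r}\big(-\nabla u\cdot\nabla\phi+b_1u\phi-\theta\phi\big)\,dx.
\]
By \eqref{energy}, its modulus is at most $C(\delta^{3/2}+\eta)\|V\|_{C^1(\Sigma)}$. Finally, $\delta\le\|V\|_{C^1(\Sigma)}$ and $\delta\le2\tau$, so the error in \eqref{variation} is at most $C\delta^{3/2}\|V\|_{C^1(\Sigma)}$. Since $J$ is bounded below by a positive constant, \eqref{had1} follows.\hfill$\Box$

\end{document}
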